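# On Fake Open Handlebodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider open 4-manifolds that are properly homotopy equivalent to the interior of a 1-handlebody. We associate such a manifold to every $s$-cobordism between closed 4-manifolds with torsion-free fundamental group, and show that it is not homeomorphic to the interior of a handlebody unless the two ends of the cobordism are homeomorphic. Together with the recent counterexample to the four-dimensional Borel conjecture, this gives, for every $m\ge 2$, an open 4-manifold that is properly homotopy equivalent, but not homeomorphic, to the interior of a 1-handlebody of rank $m$.

---

By a theorem of Freedman [F], an open 4-manifold that is properly homotopy equivalent to $\mathbb R^4$ is homeomorphic to $\mathbb R^4$. The next case is the interior of a *handlebody*, by which we mean a 4-ball with finitely many 1-handles attached, orientably or not. The number of 1-handles is the *rank*. Is an open handlebody determined by its proper homotopy type? In dimensions at least six the answer is yes, by Siebenmann's end theorem [S] and the $s$-cobordism theorem. In dimension four, rank one is within reach of the theory in [FQ]. From rank two on, the fundamental group is a non-abelian free group, and to our knowledge the question has remained open. For related work on closed manifolds with free fundamental group see [KL], and for the connection between four-dimensional surgery and Schottky groups see [F2].

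Two recent preprints show that the disc embedding theorem fails for free groups [O1], and that there are homotopy equivalent, non-homeomorphic, closed aspherical 4-manifolds [O2]. These results remove the expected proof of rigidity, but they do not provide a fake handlebody. The smooth theory had a similar gap between non-product $h$-cobordisms and exotic $\mathbb R^4$'s, and it was closed by ribbon $\mathbb R^4$'s. The non-product part of the cobordism is enclosed, by means of Casson handles [C], in an open manifold. If that manifold were standard, a transplant into a standard model would trivialize the cobordism; see [DF], [K, pages 98–101] and [B, Theorem 4].

This paper carries that argument over to the topological category and answers the question in the negative, in every rank $m\ge2$ (Theorem 11). We take from [B] the Whitney and accessory loops and the plan of the proof of Theorem 9. Casson handles are not available, since double point loops are now essential. We tie those loops to a fixed finite set of generators instead of killing them, and we use a finite cover to lower the rank. Theorem 11 and its corollary depend on [O2], which we quote and have not verified. Nothing else below depends on it.

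Let $(W;M_0,M_1)$ be a topological $s$-cobordism between closed connected 4-manifolds, with fundamental group $\pi$. The first part of the proof of the $s$-cobordism theorem ([FQ, §7.1], [BKKPR, Chapter 20]) uses no hypothesis on $\pi$. It gives a handle decomposition of $W$ with $r$ 2-handles, $r$ 3-handles and no others. Let $A=\bigcup A_i$ be the attaching spheres and $B=\bigcup B_j$ the belt spheres in the middle level $N$. They can be arranged as follows.

- The equivariant intersection numbers are $\lambda(A_i,B_j)=\delta_{ij}$.
- The map $\pi_1(N-(A\cup B))\to\pi$ is an isomorphism.
- The extra intersection points are paired by framed immersed Whitney discs, with disjointly embedded boundaries, whose interiors miss $A\cup B$.

Let $X$ be a regular neighborhood of $A\cup B$, made connected by adding 1-handles. Surgery on $B$ turns $X$ into a compact manifold $Y_0$, and surgery on $A$ turns it into $Y_1$. Then $M_i=(N-\operatorname{int}X)\cup Y_i$. The Whitney discs meet $\partial X=\partial Y_0$ in a framed link $\Gamma_0$.

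If a 4-manifold $L$ contains $Y_0$ in its interior, we write $L^\tau=(L-\operatorname{int}Y_0)\cup Y_1$. We call $L$ *inert* if there is a homeomorphism $L\to L^\tau$ that is the identity on the boundary. A manifold containing a compact inert submanifold is inert. Since $M_0^\tau=M_1$, the manifold $M_0$ is inert exactly when it is homeomorphic to $M_1$.

For a compact smooth 4-manifold $K$ and a framed link $\Gamma\subset\partial K$, let $Z(K,\Gamma)$ be the result of adding a collar to $K$ and attaching 2-handles along $\Gamma$. We extend the cores of these handles through the collar, so that they are bounded by $\Gamma$.

We will use the following standard model. Suppose that some double points of an immersed surface $S$ are paired by Whitney circles. Attach 2-handles to a regular neighborhood of $S$ along these circles, with the Whitney framings. The cores are embedded Whitney discs, and the Whitney moves change $S$ into a surface $S'$. These moves are inverse to finger moves along disjoint arcs. Hence:

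$(*)$ *The resulting manifold is a regular neighborhood of $S'$ with one 1-handle attached for each pair of double points.*

**Lemma 1.** *$Z(Y_0,\Gamma_0)$ is an inert handlebody.*

*Proof.* In $Z(X,\Gamma_0)$ the Whitney moves give an isotopy, fixed on the boundary, from $A$ to a family $A'$ that meets $B$ in only $r$ points. By $(*)$, $Z(X,\Gamma_0)$ consists of $r$ punctured copies of $S^2\times S^2$, which are neighborhoods of the wedges $A_i'\cup B_i$, together with 1-handles. Surgery on either factor turns a punctured $S^2\times S^2$ into a 4-ball. So surgery on $B$, which gives $Z(Y_0,\Gamma_0)$, gives a handlebody. Surgery on $A'$ differs from it by regluing $r$ balls, so the two results are homeomorphic rel boundary. Finally, surgery on $A'$ is homeomorphic rel boundary to surgery on $A$, which gives $Z(Y_0,\Gamma_0)^\tau$. $\square$

Next we describe the open manifolds that take the place of ribbon $\mathbb R^4$'s. Recall that $\pi_1(\partial Z)\to\pi_1(Z)$ is an isomorphism for every handlebody $Z$.

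**Definition 2.** A *tower* in a handlebody $Z$ is a sequence of compact smooth codimension-zero submanifolds $K_n\subset\operatorname{int}Z$, $n\ge1$, with $K_n\subset\operatorname{int}K_{n+1}$, such that:

(a) $V_n=Z-\operatorname{int}K_n$ is obtained from a collar of $\partial K_n$ by attaching 2-handles;

(b) the cores of these handles are homotopic in $V_n$, rel boundary, into $K_{n+1}-\operatorname{int}K_n$.

**Theorem 3.** *Let $R=\bigcup K_n$ be the union of a tower in $Z$. Then the inclusion $R\to Z$ is a homotopy equivalence, each map $\pi_1(R-K_n)\to\pi_1(R)$ is an isomorphism, and $R$ is properly homotopy equivalent to $\operatorname{int}Z$.*

*Proof.* Put $U_n=R-\operatorname{int}K_n$. By (a) and (b), for each $m$ there is a deformation of $Z$ into $K_{m+1}$ that fixes $K_m$ and keeps $V_m$ inside itself. Every compact subset of $R$ lies in some $K_m$. So all relative homotopy groups of $(Z,R)$ and of $(V_n,U_n)$ vanish, and both inclusions are homotopy equivalences.

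Turned upside down, $V_n$ is a collar of $\partial Z$ with 2-handles attached. So $\pi_1(\partial Z)\to\pi_1(V_n)$ is onto. It is also injective, as one sees by composing with $\pi_1(V_n)\to\pi_1(Z)$. This proves the second assertion. It also shows that the dual handles are attached along null-homotopic circles, so $V_n$ retracts to $\partial Z$.

We claim that the inclusion $V_{n+1}\to V_n$ is homotopic, rel $\partial Z$, to a map into $\partial Z$. Let $\Lambda=\mathbb Z[\pi_1Z]$. By the Hurewicz theorem in the universal covers,
$$\pi_2(V_n,\partial Z)\cong H_2(V_n,\partial Z;\Lambda).$$
This module is free on the cocores of the handles in (a), and the coordinates of a class are its equivariant intersection numbers with the cores. By (b), the cores can be homotoped off $V_{n+1}$. So the cocores of $V_{n+1}$ are trivial in $\pi_2(V_n,\partial Z)$. Since $V_{n+1}$ deformation retracts to the union of $\partial Z$ and these cocores, the claim follows.

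Choose maps $g_n:\partial Z\to U_n$ that are homotopic in $V_n$ to the inclusion. Then $g_n$ and $g_{n+1}$ are homotopic in $U_n$, and $g_1$ extends to a homotopy equivalence $Z\to R$. This extension and these homotopies define a map
$$g:\ \operatorname{int}Z\cong Z\cup(\partial Z\times[1,\infty))\longrightarrow R,\qquad g(\partial Z\times[n,\infty))\subset U_n .$$
It is proper and it is a homotopy equivalence. Both manifolds have one end.

The restriction of $g$ to $\partial Z\times[n,\infty)\to U_n$ is an isomorphism on $\pi_1$. It is injective on every $\pi_i$, because $V_n$ retracts to $\partial Z$. Its image in $\pi_i(U_n)$ is invariant under $\pi_1(U_n)$, so by the claim it contains the image of $\pi_i(U_{n+1})$. Thus $g$ induces isomorphisms of all homotopy pro-groups at the end. A proper map of one-ended, finite-dimensional, locally finite complexes that induces isomorphisms on the homotopy groups and on these pro-groups is a proper homotopy equivalence ([Br]; see also [G, §17.1]). $\square$

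We now build towers ambiently. Let $M$ be a connected smooth 4-manifold without boundary. An immersed disc bounded by a framed circle is called *framed* if the framing extends over its normal bundle.

**Definition 4.** Let $K\subset M$ be a compact codimension-zero submanifold, let $E=M-\operatorname{int}K$, and let $\Gamma\subset\partial K$ be a framed link. The pair $(K,\Gamma)$ is *admissible* if:

(a) $Z(K,\Gamma)$ is a handlebody;

(b) $E$ is connected and $\pi_1(E)\to\pi_1(M)$ is an isomorphism;

(c) each component of $\Gamma$ bounds a framed immersed disc in $E$.

By (c), the inclusion of $K$ induces a homomorphism $\rho:\pi_1Z(K,\Gamma)\to\pi_1M$. The pair is *full* if $\rho$ is onto.

The next lemma supplies the accessory loops.

**Lemma 5.** *Let $(K,\Gamma)$ be admissible. Suppose that $Z(K,\Gamma)$ is obtained from a handlebody $Z$ by attaching 1-handles $h_1,\dots,h_s$, and that $\rho(\pi_1Z)=\pi_1M$. Then framed circles $a_1,\dots,a_s$ can be added to $\Gamma$ so that the new pair is full and admissible, and the 2-handle on $a_p$ cancels $h_p$.*

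*Proof.* Let $a_p$ run once over $h_p$ and return along an arc in $\partial Z$. Since $\pi_1(\partial Z)$ maps onto $\pi_1M$, we can choose the arc so that $\rho(a_p)=1$. Make the $a_p$ disjoint and embedded, and isotope them off the belt regions of the 2-handles on $\Gamma$. They now lie in $\partial K-\Gamma$. They are null-homotopic in $M$, and therefore in $E$. Choose immersed discs for them in $E$, and give the $a_p$ the framings induced by these discs. The 2-handles cancel the $h_p$ whatever the framings are. $\square$

From now on we assume that $\pi_1M$ has *no orientation-reversing element of order two*. This holds if $M$ is orientable or if $\pi_1M$ is torsion-free. The self-intersection number of a framed disc $D$ satisfies $\mu(D)+\overline{\mu(D)}=\lambda(D,D)$, so under our assumption $\lambda(D,D)=0$ implies $\mu(D)=0$.

**Lemma 6.** *Let $(K,\Gamma)$ be full and admissible. Then there are a full admissible pair $(K',\Gamma')$ with $K\subset\operatorname{int}K'$ and a diffeomorphism $\varphi:Z(K',\Gamma')\to Z(K,\Gamma)$ that is the identity on $K$. Moreover, the cores of the 2-handles on $\Gamma$ are homotopic rel boundary, in $Z(K,\Gamma)-\operatorname{int}K$, into $\varphi(K'-\operatorname{int}K)$.*

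*Proof.* Write $Z=Z(K,\Gamma)$ and $\Lambda=\mathbb Z[\pi_1M]$. Let $D_i\subset E$ be framed immersed discs bounded by the components $\gamma_i$ of $\Gamma$.

First we find dual spheres. Since $Z$ is homotopy equivalent to a graph, $H^2(Z;\Lambda)=0$. So the map $H^1(K;\Lambda)\to H^2(Z,K;\Lambda)$, which is evaluation on the $\gamma_i$, is onto. Restricting to $\partial K$ and applying Poincaré duality, we get classes in $H_2(\partial K;\Lambda)$ whose intersection numbers with the $\gamma_i$ form the identity matrix. Let $g_j$ be their images in $H_2(E;\Lambda)=\pi_2(E)$. Then $\lambda(D_i,g_j)=\delta_{ij}$. Also $\lambda(g_i,g_j)=0$, because the classes can be placed at different levels of a collar of $\partial E$. The class $w_2$ vanishes on $g_j$, because the boundary of the universal cover of $E$ is an orientable 3-manifold. So we may represent the $g_j$ by framed immersed spheres.

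Next we modify the discs. Let $u_{ii}\in\Lambda$ represent $\mu(D_i)$, let $u_{ij}=\lambda(D_i,D_j)$ for $i<j$, and let $u_{ij}=0$ for $i>j$. Then $\lambda(D_i,D_j)=u_{ij}+\overline{u_{ji}}$ for all $i$ and $j$. Replace $D_i$ by $D_i-\sum_ju_{ij}g_j$. The new discs are framed and still dual to the $g_j$, and all their intersection and self-intersection numbers vanish.

By the geometric Casson lemma ([FQ, Chapter 1], [BKKPR, Chapter 15]), regular homotopies of the discs and the spheres make them geometrically dual. Then $\pi_1(E-D)\cong\pi_1(E)$, where $D=\bigcup D_i$. Pair the double points of $D$ by immersed Whitney discs with disjointly embedded boundaries. Correct the framings of the Whitney discs by twisting, and remove their interior intersections with $D$ by tubing into copies of the $g_j$. They remain framed, since the $g_j$ are framed.

Let $K'$ be a regular neighborhood of $K\cup D$, and let $\Gamma''\subset\partial K'$ be the framed link of Whitney circles. Conditions (b) and (c) of Definition 4 hold for $(K',\Gamma'')$. In $Z(K',\Gamma'')$ the Whitney moves change $D$ into disjoint embedded framed discs. So $(*)$ identifies $Z(K',\Gamma'')$ with $Z$ with 1-handles attached. This identification is the identity on $K$, and under it $D$ is homotopic, rel boundary and outside $\operatorname{int}K$, to the union of the cores.

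Thus $(K',\Gamma'')$ is admissible, and $\rho(\pi_1Z)=\pi_1M$. Lemma 5 enlarges $\Gamma''$ to a link $\Gamma'$ whose additional 2-handles cancel the new 1-handles. The cancellation takes place near $\partial Z$, away from $K$ and the cores, and it gives $\varphi$. $\square$

**Theorem 7.** *Let $(K,\Gamma)$ be admissible in $M$, and suppose that $\pi_1M$ is generated by $k$ elements. Then there are a handlebody $Z\supset Z(K,\Gamma)$ of rank $k$ and a tower $\{K_n\}$ in $Z$ with $K\subset\operatorname{int}K_1$, such that the inclusion $K\to M$ extends to an embedding of $R=\bigcup K_n$ in $M$ that is onto on $\pi_1$.*

*Proof.* Choose a small 3-ball in $\partial K-\Gamma$. We may regard it as lying on the 0-handle of $Z(K,\Gamma)$. Choose $k$ disjoint arcs in $E$, with ends in this ball, that represent generators of $\pi_1M$. Let $K_1$ be a regular neighborhood of the union of $K$ and these arcs. By general position, $(K_1,\Gamma)$ is admissible. Apply Lemma 5 to cancel the original 1-handles of $Z(K,\Gamma)$. We get a full admissible pair $(K_1,\Gamma_1)$ for which $Z=Z(K_1,\Gamma_1)$ has rank $k$ and contains $Z(K,\Gamma)$.

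Lemma 6, applied repeatedly, gives pairs $(K_n,\Gamma_n)$ in $M$ and diffeomorphisms $\varphi_n:Z(K_{n+1},\Gamma_{n+1})\to Z(K_n,\Gamma_n)$ that are the identity on $K_n$. The maps $\varphi_1\circ\cdots\circ\varphi_{n-1}$ restrict to compatible embeddings of the $K_n$ in $Z$, and their images form a tower. $\square$

Note that $Z$ is orientable exactly when $M$ is, and that $\Gamma_1$ bounds framed immersed discs in $K_2-\operatorname{int}K_1$.

We return to the $s$-cobordism $W$, and assume that $\pi$ has no orientation-reversing element of order two. The smooth structure on $Y_0$ extends over $M=M_0-\{\text{point}\}$ by [FQ, §8.2]. The Whitney discs can be taken smooth and framed, because the parity of their relative Euler numbers is determined by $w_2$, and local kinks change these numbers by two. By Lemma 1, $(Y_0,\Gamma_0)$ is admissible in $M$.

So, for every sufficiently large $k$, Theorem 7 gives an open manifold $R\supset Y_0$ that lies both in $M_0$ and in a handlebody $Z$ of rank $k$. We say that $R$ is *associated to* $W$. The handlebody $Z$ is inert, since it contains $Z(Y_0,\Gamma_0)$.

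A topologically embedded handlebody is called *flat* if its boundary is bicollared. The following lemma plays the role that the uniqueness of smooth 4-balls plays in [K] and [B].

**Lemma 8.** *Let $H$ be a flat handlebody in the interior of a handlebody $Z$, with $\pi_1H\to\pi_1Z$ an isomorphism. Then $Z-\operatorname{int}H$ is homeomorphic to $\partial H\times I$.*

*Proof.* Nielsen transformations are realized by handle slides. So we may choose the handle decomposition of $H$ so that its 1-handles represent the standard basis of $\pi_1Z$. By Quinn's smoothing theorem for 0- and 1-handles [FQ, §8.1], an ambient isotopy makes the embedding smooth near the spine of $H$. Using the bicollar, a further ambient isotopy shrinks $H$ to a smooth regular neighborhood of this spine. The spine is homotopic to the standard spine of $Z$, and homotopic graphs in a smooth 4-manifold are isotopic. The complement of a regular neighborhood of the standard spine is a collar. $\square$

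**Theorem 9.** (Compare with Theorem 4 in [B].) *Let $R$ be associated to $W$. Suppose that a flat handlebody $H\subset R$ contains $Y_0$ in its interior, and that $\pi_1H\to\pi_1R$ is an isomorphism. Then $M_0$ and $M_1$ are homeomorphic. In particular, this is so if $R$ is homeomorphic to the interior of a handlebody.*

*Proof.* View $H$ inside $Z$. By Theorem 3 and Lemma 8, $Z=H\cup(\partial H\times I)$, and so $Z^\tau=H^\tau\cup(\partial H\times I)$. Absorbing the collars gives homeomorphisms $H\to Z$ and $H^\tau\to Z^\tau$ that agree on the boundary. Since $Z$ is inert, so is $H$. Now view $H$ inside $M_0$. It follows that $M_0$ is inert.

For the last assertion, remove a sufficiently thin open collar from the handlebody whose interior is $R$. What remains is a suitable $H$. $\square$

So far the rank depends on $\pi$. This dependence can be removed.

**Theorem 10.** *Let $M_0$ and $M_1$ be closed connected 4-manifolds that are $s$-cobordant and not homeomorphic, and suppose that $\pi_1M_0$ has no orientation-reversing element of order two. Let $Z'$ be any handlebody of rank $m\ge2$, non-orientable if $M_0$ is non-orientable. Then $\operatorname{int}Z'$ contains an open set $R'$ that is properly homotopy equivalent to $\operatorname{int}Z'$ and is not homeomorphic to the interior of any handlebody.*

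*Proof.* Write $Z'=P\times I$, where $P$ is a 3-dimensional handlebody. Choose a connected $d$-fold cover $p:\widetilde P\to P$, with $d$ large, that is orientable exactly when $M_0$ is. Its rank is $k=d(m-1)+1$. Let $R=\bigcup K_n\subset Z$ be associated to the $s$-cobordism, with $Z$ of rank $k$.

By general position, $\widetilde P$ has a spine on which $p$ is injective. Let $Q$ be a thin regular neighborhood of this spine. Then $p$ embeds $Q$, and $\widetilde P-\operatorname{int}Q$ is a collar. We have $p^{-1}(p(Q))=Q\sqcup Q'$, where $Q'$ is a $(d-1)$-fold cover of $p(Q)$.

By Theorem 3 there is a smooth handlebody $G\subset R-K_2$ with $\pi_1G\to\pi_1R$ an isomorphism. It has the same rank and orientability as $Q\times I$, so we identify it with $Q\times I$. Let $M'$ be the interior of
$$(R-\operatorname{int}G)\ \cup\ (P\times I),$$
where $Q\times\{0\}\subset\partial G$ is glued to $p(Q)\times\{1\}$ by $p$.

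The inclusions of $Q\times\{0\}$ into $R-\operatorname{int}G$ and into $R-\operatorname{int}G-K_1$ are isomorphisms on $\pi_1$. By van Kampen's theorem, $\pi_1M'\cong\pi_1P$ is free of rank $m$, and $\pi_1(M'-K_1)\cong\pi_1M'$. Therefore $(K_1,\Gamma_1)$ is admissible in $M'$. Theorem 7 gives an open set $R'\subset M'$ that contains $K_1$ and is the union of a tower in a handlebody of rank $m$. This handlebody has the orientability of $P$, so it is $Z'$. By Theorem 3, $R'$ is properly homotopy equivalent to $\operatorname{int}Z'$. The map $\pi_1R'\to\pi_1M'$ is a surjection between free groups of rank $m$, so it is an isomorphism.

Let $\widetilde M'$ be the cover of $M'$ corresponding to $\widetilde P$. It is the interior of a union of three pieces:

- $\widetilde P\times I$;
- a copy of $R-\operatorname{int}G$, attached along $Q$;
- a $(d-1)$-fold cover of $R-\operatorname{int}G$, attached along $Q'$.

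We claim that $\widetilde M'$ embeds in $R$ by a map that is the identity on the second piece.

By Lemma 8, $R-\operatorname{int}G$ lies in $Z-\operatorname{int}G\cong\partial G\times I$. Identifying this product with an inner collar of $\partial G$, we embed $R-\operatorname{int}G$ in $G=Q\times I$ by a map that is the identity on $Q\times\{0\}$. This embedding lifts to an embedding of the third piece in a collar $Q'\times I$ attached along $Q'$. Such a collar can be absorbed into $\widetilde P\times I$ without moving $Q$. Since $\widetilde P-\operatorname{int}Q$ is a collar, $\widetilde P\times I$ is in turn homeomorphic, rel $Q$, to $Q\times I$. So the first and third pieces together embed in $G$, rel $Q$. After passing to interiors we have the required embedding. It is an isomorphism on $\pi_1$, because the second piece carries the fundamental group of both manifolds.

Suppose now that $R'$ is homeomorphic to the interior of a handlebody. Then $K_1$ lies in the interior of a flat handlebody $H'\subset R'$ with $\pi_1H'\cong\pi_1M'$. The preimage of $H'$ in $\widetilde M'$ is a flat handlebody that carries $\pi_1\widetilde M'$ isomorphically, and it contains the copy of $K_1$ in the second piece. Its image in $R$ satisfies the hypotheses of Theorem 9. Hence $M_0$ and $M_1$ are homeomorphic, a contradiction. $\square$

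It remains to supply the $s$-cobordism. We use the following two results.

1. [O2] There are closed connected aspherical topological 4-manifolds, with word-hyperbolic fundamental group, that are homotopy equivalent and not homeomorphic.
2. [Kh] Homotopy equivalent closed aspherical 4-manifolds are topologically $s$-cobordant if their fundamental group satisfies the Farrell–Jones conjectures. Word-hyperbolic groups satisfy these conjectures [BL], [BLR].

The second statement does not require orientability. The assembly isomorphism, twisted by the orientation character, shows that a homotopy equivalence is normally cobordant to the identity, and that the cobordism can be chosen with zero surgery obstruction. Five-dimensional surgery then gives an $h$-cobordism, and the Whitehead group vanishes.

The fundamental group of a closed aspherical manifold is torsion-free, so Theorem 10 applies.

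**Theorem 11.** *For every $m\ge2$ there is a smooth open 4-manifold that is properly homotopy equivalent, but not homeomorphic, to the interior of a handlebody of rank $m$. It can be taken to be an open subset of that handlebody.* $\square$

**Remark.** The statement quoted from [O2] does not specify orientability. Theorem 10 gives the non-orientable handlebody of each rank $m\ge2$ in either case. It also gives $\natural_m(S^1\times B^3)$ from any orientable pair.

**Corollary 12.** *For every $m\ge2$, the free group of rank $m$ acts freely and properly discontinuously on $\mathbb R^4$, by homeomorphisms, with a quotient that is properly homotopy equivalent to the quotient of hyperbolic 4-space by a Schottky group, but is not homeomorphic to any such quotient.*

*Proof.* The Schottky quotients are the interiors of handlebodies. Let $R'$ be a manifold given by Theorem 11. A proper homotopy equivalence lifts to a proper homotopy equivalence of universal covers. So the universal cover of $R'$ is properly homotopy equivalent to $\mathbb R^4$, and by [F] it is homeomorphic to $\mathbb R^4$. Take the action by deck transformations. $\square$

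Note that we have not decided whether $R'$ is the interior of some compact manifold other than a handlebody. Nor does the argument produce a fake connected sum of copies of $S^1\times S^3$, just as ribbon $\mathbb R^4$'s do not produce an exotic 4-sphere. We also do not know whether the proper homotopy type of an open handlebody contains uncountably many homeomorphism types, as the analogy with [DF] would suggest.

**References**

[B] Ž. Bižaca, *On ribbon $\mathbb R^4$'s*, arXiv preprint, 1995.

[BKKPR] S. Behrens, B. Kalmár, M. H. Kim, M. Powell and A. Ray (eds.), *The Disc Embedding Theorem*, Oxford University Press, 2021.

[BL] A. Bartels and W. Lück, *The Borel conjecture for hyperbolic and CAT(0)-groups*, Ann. of Math. 175 (2012).

[BLR] A. Bartels, W. Lück and H. Reich, *The K-theoretic Farrell–Jones conjecture for hyperbolic groups*, Invent. Math. 172 (2008).

[Br] E. M. Brown, *Proper homotopy theory in simplicial complexes*, in Lecture Notes in Math. 375, Springer, 1974.

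[C] A. Casson, *Three lectures on new infinite constructions in 4-dimensional manifolds*, in À la recherche de la topologie perdue, Birkhäuser, 1986.

[DF] S. De Michelis and M. Freedman, *Uncountably many exotic $\mathbb R^4$'s in standard 4-space*, J. Differential Geom. 35 (1992).

[F] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[F2] M. Freedman, *A geometric reformulation of four dimensional surgery*, Topology Appl. 24 (1986).

[FQ] M. Freedman and F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.

[G] R. Geoghegan, *Topological Methods in Group Theory*, Springer, 2008.

[K] R. Kirby, *The Topology of 4-Manifolds*, Lecture Notes in Math. 1374, Springer, 1989.

[Kh] Q. Khan, *Homotopy invariance of 4-manifold decompositions: connected sums*, Topology Appl. 159 (2012), 3432–3444.

[KL] V. Krushkal and R. Lee, *Surgery on closed 4-manifolds with free fundamental group*, arXiv:math/0103018.

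[O1] OpenAI, *A boundary-only obstruction to four-dimensional disk embedding*, preprint, 24 September 2026, github.com/openai/math.

[O2] OpenAI, *Nonhomeomorphic closed aspherical four-manifolds with the same homotopy type*, preprint, 4 October 2026, github.com/openai/math.

[S] L. Siebenmann, *The obstruction to finding a boundary for an open manifold of dimension greater than five*, thesis, Princeton University, 1965.
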